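\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\X}{\mathbb X}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\bS}{\overline S}
\newcommand{\tS}{\widetilde S}
\newcommand{\brho}{\boldsymbol\rho}
\newcommand{\st}{\mathsf s}
\newcommand{\tod}{\xrightarrow{\ \mathrm d\ }}

\title[The Incipient Attractor]{The Incipient Attractor at the Transition to Chaos for Random Diffeomorphisms}
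\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe how a random strange attractor is born when the top Lyapunov exponent $\lambda$ of a composition of independent random diffeomorphisms crosses zero. The manifold is compact, of any dimension at least two, and the nondegeneracy hypotheses involve only the derivative and the two-point motion. At $\lambda=0$ a transported measure collapses to a point. We prove that, after magnification by its own size, it converges in law to a random absolutely continuous measure on a line, whose law does not depend on the initial measure. As $\lambda\downarrow0$, the sample measures converge after magnification to the same object, and their size is $\exp(-(\sigma_0^2/2+o(1))\mathcal E/\lambda)$ with $\mathcal E$ an independent exponential variable. On the time scale $\lambda^{-2}$, logarithmic size and shape converge jointly to a Walsh Brownian motion with drift, whose rays are indexed by shapes. The results apply to a compressible Kraichnan flow on the two-dimensional torus.
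\end{abstract}
\maketitle

\section{Introduction}

Let $f_n$, $n\in\mathbb Z$, be independent diffeomorphisms of a compact manifold with common law $\mu$, and let $m_\mu$ be a stationary measure. Particles released in the remote past and driven by the same noise are distributed at time $n$ according to the \emph{sample measure}
\[
\nu_n=\lim_{i\to\infty}(f_n\circ\cdots\circ f_{-i})_*m_\mu .
\]
Under mild assumptions its nature is decided by the top Lyapunov exponent $\lambda_\mu$. Le Jan \cite{LeJan} showed that it is atomic when $\lambda_\mu<0$. Ledrappier and Young \cite{LY} showed that it is a random SRB measure when $\lambda_\mu>0$. A change of sign of the exponent thus turns a random sink into a random strange attractor.

These two theorems leave open what happens in between. Yu, Ott and Chen \cite{YOC} observed that, just on the chaotic side, the particle distribution is usually very small and bursts intermittently, and they studied the scaling of this effect heuristically. How small is the newborn attractor? Does it have one length scale or many? What is seen when it is magnified, and is anything left of it at the critical point?

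The rigorous theory of the transition has mostly concerned one distance at a time. Baxendale and Stroock \cite{BS,Bax91} analysed the two-point motion of a stochastic flow for each sign of the exponent, and Baxendale \cite{Bax94} treated the bifurcation of a stationary law from a fixed point. Cranston, Gess and Scheutzow \cite{CGS} proved weak synchronization for certain isotropic flows with zero exponent. Goverse, Homburg and Lamb \cite{GHL} established intermittency of the two-point motion for random circle endomorphisms, and raised the problems of higher dimension and of parameter dependence near the transition. For random Blaschke products, where the sample measures are explicit, the transition was studied by Gonz\'alez-Tokman and Oldfield \cite{GTO}. Our starting point is the paper of Chalhoub, Lamb and Rasmussen \cite{CLR}. They found critical exponents and a diffusion limit, on the time scale $\lambda_\mu^{-2}$, for the norm of a single vector under a near-critical product of random matrices.

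This paper gives a near-critical theory for nonlinear systems and for the entire particle distribution. To a non-atomic probability measure $\rho$ we attach a \emph{size} $R(\rho)$, which is a typical distance between two of its points, and a \emph{shape} $[\rho]$, which is its class modulo similarities. Let $\mu_0$ be a law with $\lambda_{\mu_0}=0$ and let $\rho_n=(f_n\circ\cdots\circ f_1)_*\rho$. Theorems~\ref{thm:critical} and~\ref{thm:birth} give
\[
\begin{aligned}
\bigl(-n^{-1/2}\log R(\rho_n),\,[\rho_n]\bigr)&\tod\bigl(\sigma_0|B_1|,\,\Sigma\bigr)
&&\text{for }\mu=\mu_0,\ n\to\infty,\\
\bigl(-\lambda_\mu\log R(\nu_0),\,[\nu_0]\bigr)&\tod\bigl(\tfrac12\sigma_0^2\mathcal E,\,\Sigma\bigr)
&&\text{for }\mu\to\mu_0,\ \lambda_\mu>0 .
\end{aligned}
\]
Here $\sigma_0^2$ is the asymptotic variance of the derivative cocycle, $B_1$ is standard normal and $\mathcal E$ is exponential with mean one. The random shape $\Sigma$ is independent of the first coordinate, has the same law in both lines, and is almost surely the shape of an absolutely continuous measure on a line. We call it the \emph{incipient attractor}, by analogy with Kesten's incipient infinite cluster \cite{Kesten}, which also has a critical and a supercritical construction.

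Both limits come from Theorem~\ref{thm:walsh}, which allows either sign of $\lambda_\mu$. In the diffusive scaling, the logarithmic size becomes a reflected Brownian motion with drift. The shape is constant during each excursion and is drawn afresh for the next one. The limit is therefore a Walsh Brownian motion \cite{Walsh,BPY}. Such limits are known for some queues and perturbed random walks \cite{AC,PP}. We know of no earlier limit theorem for the shape of a transported measure at zero Lyapunov exponent.

The separation of size from shape has a consequence for dimensions. The correlation dimension computed from the \emph{averaged} two-point law is given by a zero of the moment Lyapunov function \cite{BS,Bax91}. For the planar Kraichnan flow of compressibility $\wp$ it equals $(2-4\wp)/(1+2\wp)$ \cite{BGH}, which vanishes at the transition. By Theorem~\ref{thm:birth}(2), the correlation dimension of almost every \emph{realization} stays bounded away from zero.

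The proof has three steps. The first shows that the bulk of the measure has a single scale. Let $S_n$ be the logarithmic growth of one tangent vector. Every distance in a finite configuration is comparable, with tight ratios, to $\exp(S_n-\max_{m\le n}S_m)$. The reason is that during a burst the diameter cannot grow beyond that of the manifold, while much smaller distances are unconstrained and catch up with it. Near the diagonal we use Lyapunov functions in the spirit of \cite{BS}, together with contraction of angles in the mean as in Le Page \cite{LePage}.

The second step shows that the shape forgets the initial measure. Deriving pathwise statements from the two-point motion by a second moment is a familiar method \cite{LeJan,DKK}. Here, however, the relevant scale is random and of order $e^{-\sqrt n}$. We use the kernel $|x-y|^\eps/\eps$ with $\eps\approx n^{-1/2}$. It is of negative type \cite{Schoenberg} and gives comparable weight to all the scales that can occur. The cancellation we need is then the Neumann boundary condition for reflected Brownian motion. No irreducibility of the motion of three or more points is required. The third step identifies the shape during a long excursion by restarting the system at the record times of $S_n$.

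We assume a Doeblin condition, which excludes finitely supported noise, so our theorems do not contain those of \cite{CLR}. The law of $\Sigma$ is constructed as a limit, and we have no formula for it.

\section{Setup and Statement of the Main Results}

Let $M\subset\R^q$ be a compact smooth submanifold without boundary, of dimension at least two, scaled to have diameter at most one. All distances are Euclidean. For a $C^2$ diffeomorphism $f$ of $M$, we extend $Df(x)$ by zero on the normal space. Let $N(f)$ be the least $N\ge e$ such that, for all $x,y\in M$,
\begin{equation}\label{eq:N}
\begin{gathered}
N^{-1}|x-y|\le|f(x)-f(y)|\le N|x-y|,\qquad \|Df(x)-Df(y)\|\le N|x-y|,\\
|f(y)-f(x)-Df(x)(y-x)|\le N|x-y|^2 .
\end{gathered}
\end{equation}
Fix a family $\mathcal M$ of probability laws on $\operatorname{Diff}^2(M)$ and a law $\mu_0\in\mathcal M$. The notation $\mu\to\mu_0$ means weak convergence within $\mathcal M$ for the $C^1$ topology.

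Let $f_n$ be independent with law $\mu$. Write $F_n=f_n\circ\cdots\circ f_1$, $\cF_n=\sigma(f_1,\dots,f_n)$ and $\rho_n=(F_n)_*\rho$. For a unit tangent vector $v$ put
\[
S_n=\log|DF_nv|,\qquad v_n=e^{-S_n}DF_nv,\qquad \bS_n=\max_{0\le m\le n}S_m,\qquad W_n=\bS_n-S_n .
\]
The lines $\R v_n$, with their base points, form a Markov chain on the projective tangent bundle. We make the following assumptions throughout.
\begin{enumerate}[label=(H\arabic*)]
\item For some $p>0$, $\sup_{\mu\in\mathcal M}\int N^p\,d\mu<\infty$.
\item There are $n_1\ge1$ and $c>0$ such that, for each $\mu\in\mathcal M$, all $n_1$-step transition probabilities of the projective chain dominate a common measure of mass $c$.
\end{enumerate}
Then the stationary measure $m_\mu$ on $M$ is unique. The top exponent $\lambda_\mu=\lim\E[S_n]/n$ and the variance $\sigma_\mu^2=\lim\E[(S_n-n\lambda_\mu)^2]/n$ exist and do not depend on $v$. The other hypotheses concern $\mu_0$ alone.
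\begin{enumerate}[label=(H\arabic*),resume]
\item $\lambda_{\mu_0}=0$, the second Lyapunov exponent of $\mu_0$ (counted with multiplicity) is negative, and $\sigma_0:=\sigma_{\mu_0}>0$.
\item Under $\mu_0$, any two points come within any given positive distance of each other with positive probability. For each compact $\mathcal K\subset\{(x,y):x\ne y\}$ there is $n\geq1$ such that the laws of $(F_nx,F_ny)$, $(x,y)\in\mathcal K$, dominate a common nonzero measure.
\end{enumerate}
One statement uses a further controllability condition.
\begin{enumerate}[label=(H\arabic*),resume]
\item For each non-atomic $\rho$ and each nonempty weakly open set $\mathcal O$ of probability measures on $M$, $\Prob_{\mu_0}(\rho_n\in\mathcal O)>0$ for all large $n$.
\end{enumerate}
Section~\ref{sec:example} verifies all five conditions for an explicit family of flows.

\begin{definition}
The \emph{size} of a non-atomic probability measure $\rho$ on $\R^q$ is the unique $R=R(\rho)>0$ with
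$\iint2^{-|x-y|/R}\,d\rho(x)\,d\rho(y)=\frac12$.
Its \emph{shape} $[\rho]$ is its class modulo the similarities of $\R^q$. Shapes converge if they have weakly convergent representatives. The space of shapes is denoted by $\X$. A metric $d_\X\le1$ for this convergence is given in Section~\ref{sec:clouds}.
\end{definition}

For $r\ge1$, let $\cR_r$ be the set of probability measures on $M$ with $\rho(B(x,t))\le rt^{1/r}$ for all open balls. It is convex and weakly compact. We call $\rho$ \emph{regular} if it lies in some $\cR_r$. Examples are the normalized volume $\mathrm{vol}$ and normalized length on a smooth arc.

\subsection{The attractor at and above the transition}

\begin{theorem}[The incipient attractor]\label{thm:critical}
There is a probability measure $\cI$ on $\X$, depending only on $\mu_0$, with the following properties.
\begin{enumerate}
\item Under $\mu_0$, for every regular $\rho$,
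\[
\bigl(-n^{-1/2}\log R(\rho_n),\,[\rho_n]\bigr)\tod\bigl(\sigma_0|B_1|,\,\Sigma\bigr),
\]
where $B_1$ is standard normal and $\Sigma$ is independent of $B_1$ with law $\cI$.
\item $\cI$-almost every shape is represented by a measure that is carried by a line and is absolutely continuous with respect to length.
\item If \textup{(H5)} holds, the support of $\cI$ is the set of all shapes carried by a line.
\end{enumerate}
\end{theorem}

\begin{theorem}[Birth of the strange attractor]\label{thm:birth}
For $\mu$ close to $\mu_0$ with $\lambda_\mu>0$, the sample measure $\nu_0$ is almost surely non-atomic. Moreover:
\begin{enumerate}
\item As $\mu\to\mu_0$ with $\lambda_\mu>0$,
\[
\bigl(-\lambda_\mu\log R(\nu_0),\,[\nu_0]\bigr)\tod\bigl(\tfrac12\sigma_0^2\mathcal E,\,\Sigma\bigr),
\]
where $\mathcal E$ is exponential with mean one and $\Sigma$ is independent of $\mathcal E$ with law $\cI$.
\item There are $\kappa>0$ and $C<\infty$, independent of $\mu$, such that
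\[
\E_\mu\iint\Bigl[\Bigl(\frac{|x-y|}{R(\nu_0)}\Bigr)^{\kappa}+\Bigl(\frac{R(\nu_0)}{|x-y|}\Bigr)^{\kappa}\Bigr]d\nu_0(x)\,d\nu_0(y)\le C .
\]
In particular, the lower correlation dimension of $\nu_0$ is almost surely at least $\kappa$.
\end{enumerate}
\end{theorem}

\subsection{The near-critical diffusion limit}

Call $(\mu_j,\eps_j)$ a \emph{scaling sequence} with drift $\beta\in\R$ if $\mu_j\to\mu_0$, $0<\eps_j\to0$ and $\lambda_{\mu_j}/\eps_j\to\beta$. The main cases are $\mu_j=\mu_0$, with $\beta=0$, and $\eps_j=|\lambda_{\mu_j}|$, with $\beta=\pm1$.

Let $\mathcal C$ be the cone obtained from $[0,\infty)\times\X$ by collapsing $\{0\}\times\X$, with metric $|y-y'|+\min(y,y')\,d_\X$. Let $Y$ be the reflection at zero of $-\sigma_0B_t-\beta t$, where $B$ is a standard Brownian motion. Mark the excursions of $Y$ with independent shapes of law $\cI$, and let $\Sigma_t$ be the mark of the excursion containing $t$. We call $(Y_t,\Sigma_t)$ the \emph{Walsh process} with drift $-\beta$. For $\beta>0$ it has a stationary version, whose marginal is the product of $\cI$ and the exponential law of mean $\sigma_0^2/(2\beta)$.

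\begin{theorem}[Walsh limit]\label{thm:walsh}
Let $(\mu_j,\eps_j)$ be a scaling sequence with drift $\beta$, and put $n(t)=\lfloor t/\eps_j^2\rfloor$. Let $\rho,\rho'\in\cR_r$, where $r$ is fixed and $\rho,\rho'$ may depend on $j$.
\begin{enumerate}
\item The process $\bigl(-\eps_j\log R(\rho_{n(t)}),[\rho_{n(t)}]\bigr)_{t\ge0}$ converges in law in $D([0,\infty),\mathcal C)$ to the Walsh process with drift $-\beta$.
\item For each $t>0$, $d_\X([\rho_{n(t)}],[\rho'_{n(t)}])\to0$ in probability.
\item If $\eps_j=\lambda_{\mu_j}$, then $\bigl(-\eps_j\log R(\nu_{n(t)}),[\nu_{n(t)}]\bigr)_{t\ge0}$ converges in law to the stationary Walsh process with drift $-1$.
\end{enumerate}
\end{theorem}

\section{Organization of the Paper}

Section~\ref{sec:linear} contains estimates for $S_n$. Section~\ref{sec:config} compares the distances in a finite configuration with $e^{-W_n}$, and Section~\ref{sec:clouds} passes from configurations to measures. Loss of memory at criticality is proved in Section~\ref{sec:memory}. Section~\ref{sec:walsh} constructs $\cI$ and proves Theorems~\ref{thm:critical}(1) and~\ref{thm:walsh}(1),(2). The sample measures are treated in Section~\ref{sec:sample} and the geometry of $\cI$ in Section~\ref{sec:geometry}. Section~\ref{sec:example} contains the example.

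\section{The Derivative Cocycle}\label{sec:linear}

From now on $\mu$ lies in a small neighbourhood of $\mu_0$, and $\lambda=\lambda_\mu$. Constants $c,C$ are uniform in $\mu$ and in the initial points and vectors. They, and the neighbourhood, may depend on the number of points considered. Along a scaling sequence we omit the index $j$.

By (H2), the projective chain mixes in total variation at a uniform exponential rate. Hence $\psi(v)=\lim_n(\E[S_n]-n\lambda)$ exists and is uniformly bounded, and
\[
\tS_n:=S_n+\psi(v_n)-\psi(v_0)=n\lambda+\xi_1+\dots+\xi_n,
\]
where the $\xi_i$ are martingale differences with $|\xi_i|\le C\log N(f_i)$. Mixing also gives $\sum_{i\le n}\E\xi_i^2=n\sigma_\mu^2+O(1)$, and $n^{-1}\sum_{i\le n}\E[\xi_i^2\mid\cF_{i-1}]\to\sigma_\mu^2$ in $L^2$, uniformly. Thus $\lambda_\mu$ and $\sigma_\mu^2$ are uniform limits of finite-time expectations, and these are continuous in $\mu$ by (H1). The martingale invariance principle now shows that, along a scaling sequence and uniformly in $v$,
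\begin{equation}\label{eq:donsker}
\eps S_{n(t)}\tod\sigma_0B_t+\beta t,\qquad \eps W_{n(t)}\tod Y_t
\end{equation}
as processes. This is the counterpart of the diffusion limit in \cite{CLR}. We also have
\begin{equation}\label{eq:kingman}
\E\bS_n\le\lambda^+n+C\sqrt n,\qquad\text{and}\qquad \frac1n\sum_{m<n}\E W_m\le\frac C\lambda\quad\text{if }\lambda>0 .
\end{equation}
The first bound is Doob's inequality. The second is Kingman's queueing bound: the process $\widetilde W_n=\max_{m\le n}\tS_m-\tS_n$ satisfies $\E\widetilde W_{n+1}^2\le\E\widetilde W_n^2-2\lambda\E\widetilde W_n+C$.

For unit vectors $v,v'\in T_xM$ put
\[
\omega(f;v,v')=\frac{\|\wedge^2Df(x)\|}{|Df(x)v|\,|Df(x)v'|}.
\]
By mixing and (H3), $n^{-1}\E_{\mu_0}\log\omega(F_n;v,v')$ converges to a negative number, uniformly in $x,v,v'$. So there is $n_0$ such that $\E\log(2\omega(F_{n_0};v,v'))\le-1$ and $\sum_{i\le n_0}\E\xi_i^2\ge1$ for all $\mu$ near $\mu_0$. We group the maps in blocks of length $n_0$ and \emph{regard one block as one step}. This preserves the hypotheses, because $N(g\circ f)\le2N(f)^2N(g)$. The intermediate times are restored at the end of Section~\ref{sec:walsh}. Let $N_n$ be the largest value of $N$ on the initial segments of the $n$th block. For a small $\alpha\in(0,1)$ we then have
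\begin{equation}\label{eq:standing}
\E[\xi_n^2\mid\cF_{n-1}]\ge1,\qquad \E[(2\omega(f_1;v,v'))^\alpha]\le\theta<1,\qquad \E N_1^{20\alpha}\le C .
\end{equation}
Set $\gamma=\alpha/2$. The variable $\xi_1$ is centred, with variance at least one and bounded fourth moment, and $\lambda$ is small. Therefore
\begin{equation}\label{eq:convex}
\E e^{\gamma\tS_1}\ge1+2c_0\qquad\text{for some }c_0>0 .
\end{equation}
For $w\ge0$ let $\tau_w=\min\{n:S_n>w\}$. Note that $W_{\tau_w}=0$.

\begin{lemma}\label{lem:green}
Uniformly in $w\ge0$ and $n$,
\[
\E\bigl[e^{\gamma(S_{\tau_w}-w)};\tau_w<\infty\bigr]\le C,\qquad \E\sum_{m\le n}e^{-\gamma W_m}\le C(1+\E\bS_n).
\]
\end{lemma}

\begin{proof}
Let $h_m=e^{\gamma(\tS_m-w)}$ and $\Lambda=\E\sum_{m<\tau_w\wedge n}h_m$. By \eqref{eq:convex}, $2c_0\Lambda\le\E h_{\tau_w\wedge n}$. Distinguishing whether the last step has $N\le N_*$ gives
$\E h_{\tau_w\wedge n}\le CN_*^\gamma+C\Lambda\,\E[N_1^\gamma;N_1>N_*]$.
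For large $N_*$ the last term is at most $c_0\Lambda$. Hence $\Lambda$ and $\E h_{\tau_w\wedge n}$ are bounded, which proves the first estimate. For the second, split time at $\tau_0,\tau_1,\tau_2,\dots$. On $[\tau_{L-1},\tau_L)$ we have $W_m\ge L-1-S_m$, so each piece contributes at most $C$ in conditional mean. At most $\bS_n+2$ pieces begin by time $n$.
\end{proof}

\begin{lemma}[Ruin estimate]\label{lem:ruin}
Let $Z_n\ge0$ be adapted, with $Z_0=w<H$ and $Z_n\le Z_{n-1}+\log N_n$. Let $\varsigma$ be a stopping time with $\E\sup_{n\le\varsigma}|Z_n-w+S_n|^2\le C$. Assume that $\lambda=0$, or that $Z_n=w-S_n$ for $n<\varsigma$. Put $\st=\varsigma\wedge\min\{n:Z_n\ge H\}$. If $H$ is large and $|\lambda|H$ is small, then
\begin{gather*}
\E\st\le CH(1+w),\qquad |\E Z_\st-w|\le C+C|\lambda|H(1+w),\\
\E[Z_\st;Z_\st>H+\sqrt H]\le C(1+w)/H .
\end{gather*}
The filtration may be enlarged by independent randomization.
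\end{lemma}

\begin{proof}
First replace $\st$ by $\st\wedge m$. Optional stopping gives $|\E Z_\st-w|\le C+|\lambda|\E\st$. Summing over the last step gives
\[
\E[Z_\st^2;Z_\st>H+\sqrt H]\le\E\st\cdot\E[(H+\log N_1)^2;\log N_1>\sqrt H]\le H^{-2}\E\st .
\]
Before $\st$, the process $(w-\tS_n)^2$ has drift at least $1-2|\lambda|(H+C)\ge\frac12$. Hence
\[
\tfrac12\E\st\le2\E Z_\st^2+C\le4H(w+C+|\lambda|\E\st)+2H^{-2}\E\st+C .
\]
This bounds $\E\st$, and the other two estimates follow. The variables $Z_{\st\wedge m}$ are bounded in $L^2$, so we may let $m\to\infty$.
\end{proof}

Let $\mathsf P_t$ be the semigroup of $Y$, and $\mathsf P^0_t$ that of $Y$ killed at zero. For $g\in C_c^\infty(0,\infty)$, the function $\mathsf P_t^0g(y)$ is smooth in $t,y\ge0$ by the reflection formula. Put $\mathfrak e(t)=\partial_y\mathsf P^0_tg(0)$. It is positive for $t>0$ if $g\ge0$ and $g\ne0$.

\begin{lemma}\label{lem:killed}
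Fix a scaling sequence, $g\in C_c^\infty(0,\infty)$ and $y_0,t_0>0$. For large $j$ and all $w\ge0$,
\begin{equation}\label{eq:reach}
\Prob\bigl(w-S_n\ge y_0/\eps\text{ for some }n<\tau_w\bigr)\le C\eps(1+w).
\end{equation}
Moreover, with $C$ independent of $w_0$,
\begin{equation}\label{eq:entrance}
\limsup_j\ \sup_{v,\ w\le w_0,\ n\le t_0/\eps^2}\bigl|\eps^{-1}\E[g(\eps(w-S_n));n<\tau_w]-w\,\mathfrak e(\eps^2n)\bigr|\le C .
\end{equation}
\end{lemma}

\begin{proof}
Take a small $h\le y_0$ with $g=0$ on $[0,2h]$. By Lemma~\ref{lem:green}, Lemma~\ref{lem:ruin} applies to $Z=(w-S)^+$, $\varsigma=\tau_w$ and $H=h/\eps$. Markov's inequality gives \eqref{eq:reach}, which is trivial for $w\ge H$. Since $Z_\st$ is zero or at least $H$, we get, for $w\le w_0$ and large $j$,
\[
H\,\Prob(Z_\st\ge H)=w+O(1)+O(h(1+w_0)).
\]
Extend $\mathsf P_t^0g(h)$ by zero to $t<0$. It is Lipschitz in $t$, uniformly in $h$. By the Markov property at $\st$ and \eqref{eq:donsker}, the expectation in \eqref{eq:entrance} equals
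\[
\E[\mathsf P^0_{\eps^2(n-\st)}g(h);Z_\st\ge H]+o(\eps)
=\mathsf P^0_{\eps^2n}g(h)\,\Prob(Z_\st\ge H)+O(\eps^2\E\st)+o(\eps).
\]
Here $\mathsf P_t^0g(h)=h\mathfrak e(t)+O(h^2)$ and $\eps^2\E\st\le C\eps h(1+w_0)$. Let $j\to\infty$ and then $h\to0$.
\end{proof}

\section{Finite Configurations}\label{sec:config}

Consider distinct points $x^0,\dots,x^k$ and a unit vector $v\in T_{x^0}M$, all transported by $F_n$. A \emph{chord} is a difference $u_n=F_nx^i-F_nx^j$ with $i<j$. Put
\begin{gather*}
D_n=\max_u|u_n|,\qquad \ell_n=-\log D_n,\qquad \ell_n^u=-\log|u_n|,\\
\delta_n^u=\frac{|u_n\wedge v_n|}{|u_n|},\qquad b_n=\sum_u(\delta_n^u)^\alpha,\qquad G_n=\max_u|\ell_n^u-W_n| .
\end{gather*}
The aim of this section is to bound $G_n$. The errors of linearization are measured by
\[
a_n=\log\bigl(1+2N_n^2(D_{n-1}+\max_u\delta^u_{n-1})\bigr),\qquad A_n=a_1+\dots+a_n .
\]
Write $Df$ for $Df_n(F_{n-1}x^0)$. By \eqref{eq:N}, $|u_n-Df\,u_{n-1}|\le2N_nD_{n-1}|u_{n-1}|$. The direction of $u_{n-1}$ is within $2\delta^u_{n-1}$ of $\pm v_{n-1}$, and all expansion factors are at least $1/N_n$. With $\Delta$ denoting the increment at step $n$, it follows that
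\begin{gather}
|\Delta\ell^u+\Delta S|\le a_n,\qquad|\Delta\ell+\Delta S|\le a_n,\qquad \Delta G\le a_n,\label{eq:step}\\
\delta_n^u\le\frac{\|\wedge^2Df\|\,|u_{n-1}|}{|Df\,v_{n-1}|\,|u_n|}\,\delta^u_{n-1}+2N_n^2D_{n-1}.\label{eq:angle}
\end{gather}
For the bound on $\Delta G$ we used $W_n=(W_{n-1}-\Delta S)^+$ and $\ell^u_n\ge0$.

The direction of $u_{n-1}$ is also within $CD_{n-1}$ of a unit vector $v'$ tangent at $F_{n-1}x^0$. If $N_n^2D_{n-1}$ is below a small constant, then $|u_n|/|u_{n-1}|\ge|Df\,v'|/2$. Otherwise we use $\delta_n^u\le1$. In both cases $\delta_n^u\le2\omega(f_n;v_{n-1},v')\delta^u_{n-1}+CN_n^2D_{n-1}$. Thus
\begin{equation}\label{eq:b}
\E[b_n\mid\cF_{n-1}]\le\theta b_{n-1}+CD_{n-1}^\alpha,\qquad a_n+b_n\le CN_n^{4\alpha}(b_{n-1}+D_{n-1}^\alpha).
\end{equation}
Clearly also $a_n\le4\log N_n$.

\begin{lemma}[Excursions near the diagonal]\label{lem:deep}
Let $K$ be large and $T=\min\{n\ge0:\ell_n\le K\}$. For small $\kappa>0$:
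\begin{enumerate}[label=\textnormal{(\roman*)}]
\item $\E e^{\kappa A_T}\le C$;
\item $\E\sum_{n=1}^Ta_n(1+\ell_{n-1}+\log N_n)\le C(1+\ell_0b_0)$;
\item if $\lambda\ge0$, then $\E[(1+\ell_n)e^{\kappa A_n};n<T]+\lambda\,\E\sum_{m<T}e^{\kappa A_m}\le C(1+\ell_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We compute one-step drifts from a state with $\ell>K$. For $h=e^{\gamma\psi(v)}D^\gamma$, \eqref{eq:step} gives $h_1\ge h_0e^{\gamma\tS_1}(1-\gamma a_1)$. By \eqref{eq:convex} and \eqref{eq:b}, $\E\Delta h\ge cD^\gamma-CD^\gamma(b+D^\alpha)$. Since $\alpha=2\gamma$, for large $K$ the bounded function $\chi=C+b-h\ge1$ satisfies
\[
\E\Delta\chi\le-c(b+D^\gamma).
\]
Put $\hat b=(C_0+\ell)b$. From \eqref{eq:b} and $\Delta\ell\le\log N_1$ we get
$\E\hat b_1\le(C_0+\ell)(\theta b+CD^\alpha)+C(b+D^\alpha)$.
So $\E\Delta\hat b\le-c\hat b+CD^\gamma$ if $C_0$ is large. Also $\E\Delta(\ell-\psi)\le-\lambda+C(b+D^\alpha)$. For large $C_1$, the function $\hat\chi=\ell-\psi+\hat b+C_1\chi$ is therefore comparable to $1+\ell$, and
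\[
\E\Delta(\hat b+C_1\chi)\le-c(\hat b+D^\gamma),\qquad \E\Delta\hat\chi\le-\lambda-c(\hat b+D^\gamma).
\]
The first inequality gives $\E\sum_{n<T}(\hat b_n+D_n^\gamma)\le C(1+\ell_0b_0)$, and (ii) follows by \eqref{eq:b}. Again by \eqref{eq:b},
\[
\E[(e^{\kappa a_1}-1)\chi_1]\le C\kappa(b+D^\gamma),\qquad \E[(e^{\kappa a_1}-1)\hat\chi_1]\le C\kappa(\hat b+D^\gamma).
\]
For small $\kappa$, both $e^{\kappa A_n}\chi_n$ and $e^{\kappa A_n}\hat\chi_n+\lambda\sum_{m<n}e^{\kappa A_m}$ are thus supermartingales up to time $T$. This proves (i) and (iii).
\end{proof}

Fix $K$ so that the lemma holds both for $k+1$ points and for two points, and let $K_1>K$. Put $T_0=T$. Let $T_i'$ be the first time after $T_i$ with $\ell>K_1$, and let $T_{i+1}$ be the first time after $T_i'$ with $\ell\le K$. These times may be infinite. We call $[T_i,T_{i+1}]$ a \emph{cycle} and write $A^{(i)}=A_{T_{i+1}}-A_{T_i}$.

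\begin{lemma}[Bursts equalize scales]\label{lem:cycle}
If $K_1$ is large, then $T_i'-T_i$, $\ell_{T_i'}$ and $A^{(i)}$ have uniformly bounded exponential moments of some order, given $\cF_{T_i}$. For all small $\kappa>0$,
\[
\E[e^{\kappa G_{T_i}};T_i<\infty]\le Ce^{\kappa G_0},\qquad
\sum_i\E[e^{\kappa G_{T_i}};T_i\le n]\le C\bigl(e^{\kappa G_0}+\E\bS_n\bigr).
\]
\end{lemma}

\begin{proof}
By (H4), the orbit closure of a tuple under the semigroup generated by $\operatorname{supp}\mu_0$ contains a tuple with fewer distinct entries, and by induction a constant tuple. The probability that $\ell$ exceeds $K_1$ within $m$ steps is lower semicontinuous in the tuple and in $\mu$. By compactness of $M^{k+1}$, it is bounded below for some $m$ and all $\mu$ near $\mu_0$. So $T_i'-T_i$ and $\Lambda=\sum_{T_i<n\le T_i'}\log N_n$ have exponential tails. With Lemma~\ref{lem:deep}(i) this proves the first assertion.

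Now condition on $\cF_{T_i}$. Let $C_*$ denote constants \emph{independent of $K_1$}; the neighbourhood of $\mu_0$ may depend on $K_1$. By optional stopping, the logarithmic growth of any tangent vector over $[T_i,T_i']$ has mean at least $-C_*$. By Lemma~\ref{lem:deep}(i), $A'=A_{T_{i+1}}-A_{T_i'}$ has mean at most $C_*$. Put $\Gamma_n=S_n+\ell_n$, so that $|\Delta\Gamma|\le a_n$. Over the cycle, $\Gamma$ increases by at least $\zeta$ and $\ell^u-\ell$ decreases by at least $\zeta^u$, where
\[
\zeta=K_1-K+(S_{T_i'}-S_{T_i})-A',\qquad \zeta^u=K_1-K-(\ell^u_{T_i'}-\ell^u_{T_i})-2A' .
\]
Suppose $\ell^u_{T_i}\ge K_2$, and apply Lemma~\ref{lem:deep}(i) to the two endpoints of $u$ from time $T_i$. It shows that $\ell^u_{T_i}-\ell^u_{T_i'}$ differs from the logarithmic growth of a tangent vector by an error of mean at most $C_*$, unless $\ell^u$ falls to $K$. In that case $\Lambda\ge K_2-K$ and the error is at most $2\Lambda$. So $\E(\ell^u_{T_i'}-\ell^u_{T_i})\le C_*$ if $K_2$ is large in terms of $K_1$. We can therefore choose $K_1$, and then $K_2$, so that $\E\zeta\ge2$, and $\E\zeta^u\ge2$ whenever $\ell^u_{T_i}\ge K_2$. These variables have exponential moments. For small $\kappa$ we get $\E e^{-\kappa\zeta}\le e^{-\kappa}$, and likewise for $\zeta^u$.

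Note that $W-\ell=\bS-\Gamma$. If $\bS$ is constant during the cycle, this quantity decreases by at least $\zeta$. Otherwise its final value is at most $A^{(i)}$, because $S\le\Gamma$. Consequently $V=e^{\kappa(W-\ell)}+\sum_ue^{\kappa(\ell^u-\ell)}$ satisfies
\[
\E[V_{T_{i+1}};T_{i+1}<\infty\mid\cF_{T_i}]\le e^{-\kappa}V_{T_i}+C .
\]
We have $V_{T_0}\le Ce^{\kappa(G_0+2A_T)}$ and $e^{\kappa G_{T_i}}\le e^{\kappa K}V_{T_i}$. Iteration gives the first bound. Summation bounds the sum in the statement by $Ce^{\kappa G_0}+C\sum_i\Prob(T_i\le n)$. Finally, $\Gamma_{T_0}\ge-A_T$ gives $\E[e^{-\kappa\Gamma_{T_i}};T_i<\infty]\le Ce^{-\kappa i}$, and $\Gamma_{T_i}\le\bS_n+K$ when $T_i\le n$. Hence
$\Prob(T_i\le n)\le Ce^{-\kappa i/2}+\Prob(\bS_n+K\ge i/2)$,
and the sum of these probabilities is at most $C(1+\E\bS_n)$.
\end{proof}

\begin{proposition}\label{prop:G}
For all small $\kappa>0$ the following hold.
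\begin{enumerate}[label=\textnormal{(\roman*)}]
\item If $G_0\le\log n$, then with probability at least $1-C/n$, for all $m\le n$,
\[
G_m+\log N_{m+1}\le C\log n,\qquad\text{and}\qquad b_m+a_{m+1}\le n^{-2}\ \text{ if }\ W_m\ge\log^3n .
\]
\item $\int_0^\infty\E[e^{\kappa G_{\tau_L}};\tau_L\le n]\,dL\le C(e^{\kappa G_0}+\E\bS_n)$.
\item If $\lambda=0$, then $\E[(1+\ell_n)e^{\kappa G_n}]\le C(e^{2\kappa G_0}+\sqrt n)$.
\item If $\lambda>0$, then $\limsup_n n^{-1}\sum_{m<n}\E e^{\kappa G_m}\le C$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{eq:step}, $G\le G_0+A_T$ up to time $T$, and $G\le G_{T_i}+A^{(i)}$ during the $i$th cycle.

(i) Only cycles with $i\le n$ matter, so the first bound follows from Lemma~\ref{lem:cycle} and a union bound. Let $J=\lceil C'\log n\rceil$. When the first bound holds and $n$ is large, $W_m\ge\log^3n$ forces $m\ge J$ and $\ell\ge\frac12\log^3n$ on $[m-J,m]$. By \eqref{eq:b}, the expectation of $b_m+a_{m+1}$ on the latter event is at most $C\theta^J+Ce^{-\gamma\log^3n}$. This is at most $Cn^{-4}$ for large $C'$. Apply Markov's inequality and sum over $m$.

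(ii) If $\tau_L\le T$, then $G_{\tau_L}=\max_u\ell^u_{\tau_L}\le G_0-L+A_T$. These levels contribute at most $Ce^{\kappa G_0}$. If $T_i<\tau_L\le T_{i+1}$, then
$S_{T_i}\le L<\Gamma_{\tau_L}\le S_{T_i}+K+A^{(i)}$.
The $i$th cycle thus contributes at most $(K+A^{(i)})e^{\kappa A^{(i)}}e^{\kappa G_{T_i}}\one_{\{T_i\le n\}}$. Now use Lemma~\ref{lem:cycle}.

(iii), (iv) Apply Lemma~\ref{lem:deep}(iii) at time $0$ and at the times $T_i'$. On $[T_i,T_i']$ use the exponential moments in Lemma~\ref{lem:cycle}. For $\lambda\ge0$ this gives
\[
\E[(1+\ell_n)e^{\kappa G_n}]+\lambda\sum_{m<n}\E e^{\kappa G_m}\le C(1+\ell_0)e^{\kappa G_0}+C\sum_i\E[e^{\kappa G_{T_i}};T_i\le n].
\]
Both claims follow from Lemma~\ref{lem:cycle} and \eqref{eq:kingman}.
\end{proof}

We also need to control the errors on the rare event that an excursion is very long.

\begin{lemma}\label{lem:freeze}
Fix a scaling sequence and $y_0>0$. Let $\cS=\{n<\tau_w,\ w-S_n\ge y_0/\eps\}$. For large $j$ and all $n,w$,
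\[
\E[\min(1,A_n);\cS]\le C\eps\bigl(1+(w-\ell_0)^++\ell_0b_0\bigr).
\]
\end{lemma}

\begin{proof}
We have
\[
\min(1,A_n)\le\sum_{i=1}^{T\wedge n}a_i\one_{\{A_{i-1}\le1\}}+\one_{\{T<n,\ A_T\le1\}} .
\]
Put $w'=1+(w-\ell_0)^+$. By \eqref{eq:step}, $w-S_i\le w'+\ell_{i-1}+\log N_i$ if $A_{i-1}\le1$, and $w-S_T\le w'+K$ if $A_T\le1$. By \eqref{eq:reach}, $\Prob(\cS\mid\cF_i)\le C\eps(1+(w-S_i)^+)$ for $i\le n$. Insert this bound in each term and use Lemma~\ref{lem:deep}(i),(ii).
\end{proof}

\section{From Configurations to Measures}\label{sec:clouds}

We test shapes by sampling distances, as is customary for metric measure spaces \cite{GPW}. For distinct points $x^1,\dots,x^k$ let
$\Theta=\bigl(\log(|x^i-x^j|/|x^1-x^2|)\bigr)_{i<j}$.
For a bounded Lipschitz function $\phi$ and a tuple $\brho=(\rho^1,\dots,\rho^k)$ of non-atomic probability measures, define the \emph{observable}
\[
\Phi(\brho)=\int\phi(\Theta)\,d\rho^1(x^1)\cdots d\rho^k(x^k),\qquad \Phi(\rho)=\Phi(\rho,\dots,\rho).
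\]
The functions $\Phi(\rho)$ are continuous on $\X$ and form an algebra. They separate shapes. Indeed, if they agree on $\rho$ and $\rho'$, then infinite independent samples from the two measures can be coupled to have proportional distances. A similarity then maps one sample to the other, and so maps $\rho$ to $\rho'$.

The definition of $R=R(\rho)$ gives
\begin{equation}\label{eq:quantile}
\rho^{\otimes2}(|x-y|\le2R)\ge\tfrac13,\qquad\rho^{\otimes2}(|x-y|\ge R/2)\ge\tfrac14 ,
\end{equation}
and consequently
\begin{equation}\label{eq:four}
\rho^{\otimes2}\Bigl(\Bigl|\log\frac{|x-y|}R\Bigr|>t+1\Bigr)\le4\,\rho^{\otimes4}\Bigl(\Bigl|\log\frac{|x^3-x^4|}{|x^1-x^2|}\Bigr|>t\Bigr).
\end{equation}
Normalize representatives so that $R=1$ and $\rho(|x|\le2)\ge\frac13$. If the laws of $\Theta$ for $k=4$ are tight over a set of shapes, then by \eqref{eq:four} these representatives are tight and their limit points are non-atomic. So the set is relatively compact in $\X$. Two facts follow. First, we may take $d_\X=\sum_i2^{-i}|\Phi_i(\rho)-\Phi_i(\rho')|$, where $|\phi_i|\le\frac12$ and the $\phi_i$ include a convergence-determining family for every $k$. Second, random shapes are tight if the mean laws of $\Theta$ are tight, and a tight law on $\X$ is determined by the means of the observables.

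We apply Section~\ref{sec:config} with a fixed vector $v$ and with $x^1,\dots,x^k$ sampled from $\brho\in\cR_r^k$, independently of the maps. For $2\kappa<1/r$, the sample mean of $e^{2\kappa G_0}$ is bounded in terms of $r$ and $\kappa$.

\begin{proposition}\label{prop:clouds}
The following hold uniformly in $v$, $\rho\in\cR_r$ and $\brho\in\cR_r^k$.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item With probability tending to one as $n\to\infty$, $\max_{m\le n}|\log R(\rho_m)+W_m|\le C\log n$.
\item The largest oscillation of $\Phi(\brho_m)$ over a subinterval of $[0,n]$ on which $W\ge\log^3n$ tends to zero in probability.
\item Under $\mu_0$, the variables $G_n$, $\log R(\rho_n)+W_n$ and $[\rho_n]$ are tight as $n\to\infty$.
\item For small $\kappa$ and $r'\ge2/\kappa$, with $C$ depending on $\kappa$ but not on $\rho$ or $r'$,
\[
\int_0^\infty\Prob(\tau_L\le n,\ \rho_{\tau_L}\notin\cR_{r'})\,dL\le\frac C{r'^2}\Bigl(\int e^{\kappa G_0}d\rho^{\otimes2}+\E\bS_n\Bigr).
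\]
\end{enumerate}
\end{proposition}

\begin{proof}
By Fubini's theorem, with probability tending to one, Proposition~\ref{prop:G}(i) holds for all but a vanishing fraction of the samples. Then (i) follows from \eqref{eq:quantile}. Part (ii) follows because each coordinate of $\Theta$ changes by at most $2a_m$ at step $m$. By Proposition~\ref{prop:G}(iii), $\Prob(G_n>t,\ \ell_n\ge\eta\sqrt n)\le Ce^{-\kappa t}/\eta$, while $\ell_n/\sqrt n\tod\sigma_0|B_1|$. So $G_n$ is tight, and \eqref{eq:quantile} and \eqref{eq:four} give the rest of (iii).

For (iv), note that the energy $I=\iint|x-y|^{-\kappa}d\rho_{\tau_L}d\rho_{\tau_L}$ is at most the sample mean of $e^{\kappa G_{\tau_L}}$. Also $\rho_{\tau_L}(B(x,t))^2\le I(2t)^\kappa$. So $\rho_{\tau_L}\in\cR_{r'}$ unless $I>r'^2/2$. Apply Markov's inequality and Proposition~\ref{prop:G}(ii).
\end{proof}

\section{Loss of Memory at Criticality}\label{sec:memory}

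In this section $\mu=\mu_0$. Let $\mathfrak n$ be an independent time with $\Prob(\mathfrak n=n)=\eps^2(1-\eps^2)^n$. For a pair $z=(x,y)$ of distinct points put $\ell(z)=-\log|x-y|$, $z_n=(F_nx,F_ny)$ and
\[
U_\eps(z)=\E\,|F_{\mathfrak n}x-F_{\mathfrak n}y|^\eps\in[0,1].
\]
A coupling argument alone would show that $U_\eps$ varies by $O(\eps)$ on compact sets. We need $o(\eps)$.

\begin{lemma}\label{lem:neumann}
There are constants $U_\eps^*$ such that $|U_\eps(z)-U_\eps^*|\le o(\eps)\,(1+\ell(z))^2$ as $\eps\to0$, uniformly in $z$.
\end{lemma}

\begin{proof}
We first find the macroscopic behaviour of $U_\eps$. Use Lemma~\ref{lem:deep}(i) up to time $T$ and Proposition~\ref{prop:G}(i) afterwards. They give $\ell_m=\max(\ell_0,\bS_m)-S_m+O(\log n)$ for all $m\le n$, with probability tending to one uniformly in $z$. By \eqref{eq:donsker}, uniformly for bounded $\eps\ell(z)$,
\[
U_\eps(z)-U_0(\eps\ell(z))\to0,\qquad U_0(y)=\int_0^\infty e^{-t}\,\E e^{-|y+\sigma_0B_t|}\,dt .
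\]
The function $U_0$ is even and solves $\frac12\sigma_0^2U_0''=U_0-e^{-|y|}$. Hence $|U_0(y)-U_0(0)|\le Cy^2$.

Next we construct a regeneration time by splitting \cite{Nummelin}. By (H4), there are $m_1$, $c_1>0$ and a probability measure $\pi$ such that the $m_1$-step kernel $Q$ of the pair satisfies $Q(z,\cdot)\ge c_1\pi$ on $\{\ell\le K\}$. This set is reached almost surely, since $A_T<\infty$ and $\sup S_n=\infty$. An \emph{attempt} starts at a visit to it, at $z'$ say, and lasts $m_1$ steps. If it ends at $z''$, declare it successful with probability $c_1\frac{d\pi}{dQ(z',\cdot)}(z'')$. After a failure, wait for the next visit. Given the past at its start, an attempt succeeds with probability $c_1$, and its endpoint then has law $\pi$. Let $\varsigma$ be the end of the first successful attempt. The number of attempts is geometric, so $\E A_\varsigma^2\le C$ by Lemma~\ref{lem:deep}(i). Put $U_\eps^*=\int U_\eps\,d\pi$, which tends to $U_0(0)$.

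Fix $h>0$ and let $H=h/\eps$. Suppose $w=\ell(z)<H$, and apply Lemma~\ref{lem:ruin} to $Z=\ell$. By the Markov property,
\[
|U_\eps(z)-U_\eps^*|\le\Prob(\mathfrak n<\st)+\bigl|\E[U_\eps(z_\st)-U_\eps^*;\mathfrak n\ge\st]\bigr| .
\]
The first term is at most $\eps^2\E\st\le C\eps h(1+w)$. Let $E$ be the event that the successful attempt starts before $\ell$ reaches $H$. Conditioning on the start of each attempt gives $\E[U_\eps(z_\varsigma)-U_\eps^*;\mathfrak n\ge\varsigma,E]=0$. The events $E$ and $\{\ell_\st<H\}$ differ only if $\ell$ climbs from $K$ to $H$ within one attempt, which has probability $o(\eps)$. So $\{\ell_\st<H\}$ contributes $o(\eps)$ to the second term. By Lemma~\ref{lem:ruin}, $\Prob(\ell_\st\ge H)\le C(1+w)/H$ and $\Prob(\ell_\st>2H)\le C(1+w)/H^2$. On $\{H\le\ell_\st\le2H\}$ the integrand is at most $Ch^2+o(1)$ in absolute value. Altogether
\[
|U_\eps(z)-U_\eps^*|\le C\eps(1+w)(h+o(1)).
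\]
For $w\ge H$ the left side is at most $1\le\eps^2w^2/h^2$. Since $h$ is arbitrary, the lemma follows.
\end{proof}

\begin{proposition}\label{prop:memory}
For every observable, $\E|\Phi(\brho_{\mathfrak n})-\Phi(\brho'_{\mathfrak n})|\to0$ as $\eps\to0$, uniformly in $\brho,\brho'\in\cR_r^k$.
\end{proposition}

\begin{proof}
Let $\vartheta$ be the difference of two of the $2k$ initial measures, and put
\[
J=-\frac1\eps\iint|x-y|^\eps\,d\vartheta_{\mathfrak n}(x)\,d\vartheta_{\mathfrak n}(y).
\]
Since $\vartheta$ has total mass zero, $\E J=-\eps^{-1}\iint(U_\eps-U_\eps^*)\,d\vartheta\,d\vartheta$. This tends to zero by Lemma~\ref{lem:neumann} and the definition of $\cR_r$. We have $s^\eps=\eps c_\eps\int_0^\infty(1-e^{-ts^2})t^{-1-\eps/2}dt$ with $c_\eps\to\frac12$. Hence, for any $R>0$,
\[
J=c_\eps R^\eps\int_0^\infty t^{-1-\eps/2}\iint e^{-t|x-y|^2/R^2}\,d\vartheta_{\mathfrak n}(x)\,d\vartheta_{\mathfrak n}(y)\,dt ,
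\]
and the inner double integral is nonnegative.

Let $\bar\rho\in\cR_r$ be the average of the $2k$ measures, and take $R=R(\bar\rho_{\mathfrak n})$. By Proposition~\ref{prop:clouds}(i), $R^{-\eps}$ is tight. So the integral over $1\le t\le2$ tends to zero in probability. Apply to all $2k$ transported measures one similarity that normalizes $\bar\rho_{\mathfrak n}$. By Proposition~\ref{prop:clouds}(iii), the resulting measures are jointly tight, with non-atomic limits. The Gaussian kernel is strictly positive definite, so in any subsequential limit the $2k$ measures coincide. The claim follows from the continuity of $\Phi$.
\end{proof}

\section{The Walsh Limit}\label{sec:walsh}

Fix an observable $\Phi$ and a unit tangent vector $v_*$. For positive integers $H,P$, let $m$ be an independent uniform integer in $[PH^2,2PH^2]$. Starting from $v_*$, put
\[
c_{H,P}=H^{-1}\,\E_{\mu_0}\bigl[(H-S_m)\,\Phi(\mathrm{vol}_m);\,m<\tau_H\bigr],\qquad
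c(\Phi)=\limsup_{P\to\infty}\,\limsup_{H\to\infty}c_{H,P}.
\]
These numbers are bounded, by optional stopping and Lemma~\ref{lem:green}. They do not depend on any scaling sequence. Now fix a scaling sequence, $t_0>0$ and $g\in C_c^\infty(0,\infty)$.

\begin{lemma}\label{lem:block}
For all $r\geq1$ and $\eta>0$ there is $H>r$ such that, for large $j$,
\[
\bigl|\E\bigl[g(\eps W_n)(\Phi(\brho_n)-c(\Phi));\,n<\tau_L\bigr]\bigr|\le\eta\,\eps H
\]
for all $v$, $\brho\in\cR_r^k$, $L\in[H-r,H]$ and $n\le t_0/\eps^2$.
\end{lemma}

\begin{proof}
We let $j\to\infty$, then $H\to\infty$, then $P\to\infty$. Write $o_H(1)$ for a quantity that vanishes uniformly after the first two limits. If $n\le2PH^2$, the expectation is $o(\eps)$ by (H1). So assume $n>2PH^2$. Put $Z_i=L-S_i$. Before $\tau_L$ we have $W_i\le Z_i\le W_i+H$. By \eqref{eq:reach}, replacing $g(\eps W_n)$ by $g(\eps Z_n)$ costs $O(\eps^2H^2)$.

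We next replace $\Phi(\brho_n)$ by $\Phi(\brho_m)$. Sample a configuration from $\brho$. By Proposition~\ref{prop:G}(i), the event $\mathcal G=\{G_m+\ell_mb_m\le H\}$ has probability $1-o_H(1)$. On $\mathcal G\cap\{m<\tau_L\}$ we have $Z_m-\ell_m\le2H$. There Lemma~\ref{lem:freeze}, applied at time $m$, bounds the conditional cost by $C\eps H$. Off $\mathcal G$ we use \eqref{eq:reach} and $\|Z_m\|_2\le C\sqrt PH$. By \eqref{eq:donsker}, the total cost is at most
\[
C\eps H\bigl(\Prob(m<\tau_L)+\sqrt{P\,\Prob(\mathcal G^c)}\bigr)\le\eps H\bigl(CP^{-1/2}+o_H(1)\bigr).
\]

Now apply \eqref{eq:entrance} at time $m$. Large values of $Z_m$ are handled by \eqref{eq:reach} and the $L^2$ bound. The expectation becomes
\begin{equation}\label{eq:doob}
\eps\,\mathfrak e(\eps^2n)\,\E\bigl[Z_m(\Phi(\brho_m)-c(\Phi));\,m<\tau_L\bigr]+O(\eps),
\end{equation}
with an implied constant independent of $H$ and $P$.

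It remains to compare the expectation in \eqref{eq:doob} with $c_{H,P}$. For fixed $H$, couple the first $2PH^2$ maps under $\mu_j$ and under $\mu_0$ so that they converge in $C^1$. Then $S_i$ and $\Phi(\brho_i)$, $i\le2PH^2$, converge uniformly in $v$ and $\brho$. Under $\mu_0$, compare the cocycles along $v$ and along $v_*$. By Proposition~\ref{prop:clouds}(i), their reflected processes $W$ differ by $O(\log H)$ with high probability, since both are close to $-\log R(\mathrm{vol}_i)$. A Brownian motion $B$ is a measurable function of $\max B-B$, by L\'evy's theorem. So the two cocycles coincide in every joint scaling limit; that is, they differ by $o(H)$ in probability, uniformly up to time $2PH^2$.

The weight $H^{-1}Z_m\one_{\{m<\tau_L\}}$ is bounded in $L^2$ for fixed $P$, and it is an almost surely continuous functional of the limiting path. It is therefore $o_H(1)$-close in $L^1$ to the weight in $c_{H,P}$. Its mean is $1+o_H(1)$, because $1-\sigma_0B$ stopped at zero is a martingale. The law of $m$ has a density bounded in terms of $P$ with respect to the geometric law of parameter $H^{-2}$. So Proposition~\ref{prop:memory} lets us replace $\Phi(\brho_m)$ by $\Phi(\mathrm{vol}_m)$. The expectation in \eqref{eq:doob} thus equals $H(c_{H,P}-c(\Phi)+o_H(1))$. Choose $P$ and then $H$ large, with $c_{H,P}$ close to $c(\Phi)$.
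\end{proof}

\begin{proposition}[Resampling]\label{prop:resample}
Let $0\le t'<t$, $n'=n(t')$, $n=n(t)$ and $\brho\in\cR_{r_0}^k$. Uniformly in $\brho$ and in $\cF_{n'}$-measurable $\Xi$ with $|\Xi|\le1$,
\[
\E\bigl[\Xi\,g(\eps W_n)(\Phi(\brho_n)-c(\Phi));\ \bS_n>\bS_{n'}\bigr]\longrightarrow0 .
\]
\end{proposition}

\begin{proof}
Call a level $L$ \emph{good} if $\brho_{\tau_L}\in\cR_r^k$ and $S_{\tau_L}\le L+r$. The levels with $\tau_L\le n$ that fail the second condition have total length at most $\sum_{i\le n}(\log N_i-W_{i-1}-r)^+$. By Lemma~\ref{lem:green}, its mean is at most $Ce^{-\gamma r}/\eps$. Given $\eta>0$, Proposition~\ref{prop:clouds}(iv) therefore gives $r$ such that
\begin{equation}\label{eq:good}
\int_0^\infty\Prob(\tau_L\le n,\ L\text{ not good})\,dL\le\frac\eta\eps,\qquad
\int_0^\infty\Prob(\tau_L\le n)\,dL=\E\bS_n\le\frac C\eps .
\end{equation}
Take $H$ from Lemma~\ref{lem:block}, with $t_0=t$. We have
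\[
\frac1H\int_0^\infty\one_{\{n'<\tau_L\le n<\tau_{L+H}\}}\,dL=\min\Bigl(1,\frac{\bS_n-\bS_{n'}}H\Bigr).
\]
The limit law of $\eps(\max_{[n',n]}S-\bS_{n'})$ has no atom at zero. So the right side equals $\one_{\{\bS_n>\bS_{n'}\}}$ with probability tending to one. Substitute the left side in the expectation, and condition on $\cF_{\tau_L}$ for each $L$. At that time $W=0$, and the remaining level is $L+H-S_{\tau_L}\le H$. The conditional expectation is at most $\eta\eps H$ in absolute value for good $L$, by Lemma~\ref{lem:block}. It is at most $C\eps H$ for every $L$, by \eqref{eq:reach}. By \eqref{eq:good}, the total is at most $C\eta$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:critical}(1) and~\ref{thm:walsh}(1),(2)]
Take $t'=0$ and $\Xi=1$ in Proposition~\ref{prop:resample}, and let $g$ increase to one. This gives
\begin{equation}\label{eq:means}
\E\,\Phi(\brho_{n(t)})\to c(\Phi)
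\end{equation}
along every scaling sequence. Under $\mu_0$, the shapes $[\mathrm{vol}_n]$ are tight by Proposition~\ref{prop:clouds}(iii). So they converge in law to a measure $\cI$ with $\int\Phi\,d\cI=c(\Phi)$. For a general scaling sequence, \eqref{eq:means} now shows that the mean laws of $\Theta$ converge to probability measures. Hence $[\rho_{n(t)}]$ is tight and converges in law to $\cI$. Applying \eqref{eq:means} to the three terms of $(\Phi(\rho_n)-\Phi(\rho'_n))^2$ shows that the mean of this square tends to zero. This proves Theorem~\ref{thm:walsh}(2).

On $\{\bS_n=\bS_{n'}\}$ we have $W\ge\log^3n$ throughout $[n',n]$, outside an event of vanishing probability. There $\Phi(\rho_n)-\Phi(\rho_{n'})\to0$ by Proposition~\ref{prop:clouds}(ii). With Proposition~\ref{prop:resample} and \eqref{eq:donsker}, we obtain, up to an error vanishing in $L^1$,
\[
\E[g(\eps W_n)\Phi(\rho_n)\mid\cF_{n'}]=\Phi(\rho_{n'})\,\mathsf P^0_{t-t'}g(\eps W_{n'})+c(\Phi)\,(\mathsf P_{t-t'}-\mathsf P^0_{t-t'})g(\eps W_{n'}).
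\]
This is the transition rule of the Walsh process. By induction, the finite-dimensional distributions of $(\eps W_{n(t)},[\rho_{n(t)}])$ converge.

The first coordinate is asymptotically equicontinuous. On a short time interval, either it stays small, and the process stays near the vertex of $\mathcal C$, or it stays away from zero, and the shape is asymptotically constant by Proposition~\ref{prop:clouds}(ii). So the process is asymptotically equicontinuous in $\mathcal C$, and it converges in law. By Proposition~\ref{prop:clouds}(i), we may replace $W$ by $-\log R$.

Finally we restore the times inside the blocks of length $n_0$. The derivation of \eqref{eq:step} applies to each initial segment of the $m$th block. Inside that block, $\log R$ therefore changes by at most $\log N_m$ and each coordinate of $\Theta$ by at most $2a_m$. By Proposition~\ref{prop:G}(i), these changes do not affect the limits. This proves Theorem~\ref{thm:walsh}(1). Theorem~\ref{thm:critical}(1) is the case $\mu_j=\mu_0$, $\eps_j=j^{-1/2}$, $t=1$.
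\end{proof}

\section{Sample Measures}\label{sec:sample}

Let $\lambda>0$. The sample measures exist by martingale convergence \cite{LeJan}. They form a stationary sequence with $\nu_n=(F_n)_*\nu_0$, and $\E[\nu_0^{\otimes k}]$ is the weak limit of the law of the $k$-point motion started from $m_\mu^{\otimes k}$. The measure $m_\mu$ has no atoms. Otherwise its heaviest atoms would form a finite invariant set with invariant complement, contradicting (H2).

\begin{proof}[Proof of Theorems~\ref{thm:birth} and~\ref{thm:walsh}(3)]
We have $\ell^u_m\le W_m+G_m$, and the ratio of two chord lengths is at most $e^{2G_m}$. Apply Proposition~\ref{prop:G}(iv) and \eqref{eq:kingman} to bounded continuous minorants of these functions, and integrate against $m_\mu^{\otimes k}$. The first bound gives $\E\iint-\log|x-y|\,d\nu_0\,d\nu_0\le C/\lambda$, so $\nu_0$ is non-atomic. The second then gives
\[
\E\int\bigl(|x^3-x^4|/|x^1-x^2|\bigr)^{\kappa/2}d\nu_0^{\otimes4}\le C .
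\]
With \eqref{eq:four}, this proves Theorem~\ref{thm:birth}(2) for a smaller $\kappa$.

We next show that the sample measures return to a fixed set $\cR_r$ on the time scale $\lambda^{-2}$. Let $P$ be large and $J=\lfloor P/\lambda^2\rfloor$. We claim that, for large $r$,
\begin{equation}\label{eq:return}
\Prob(\nu_i\notin\cR_r\text{ for all }0<i\le J)\le C/P+CP/r^2 .
\end{equation}
By stationarity, this probability is the mean frequency, over $i<n$, of the windows $(i,i+J]$ that avoid $\cR_r$. We let $n\to\infty$ with $\mu$ fixed. We have $\bS_{i+J}-\bS_i\ge S_{i+J}-S_i-W_i$. By Chebyshev's inequality and \eqref{eq:kingman}, the windows with $\bS_{i+J}-\bS_i<1/\lambda$ have mean frequency at most $C/P$. Each other window avoiding $\cR_r$ supplies an interval of levels $L$, of length at least $1/\lambda$, with $\nu_{\tau_L}\notin\cR_r$. Each level is supplied by at most $J$ windows.

By Theorem~\ref{thm:birth}(2), there is an exponent $\kappa'$, independent of $\mu$, with $\int e^{\kappa'G_0}d\nu_0^{\otimes2}<\infty$ almost surely. Apply Proposition~\ref{prop:clouds}(iv) conditionally on $\nu_0$. The upper mean frequency of the windows of the second kind is then at most $\lambda J\cdot C\lambda/r^2\le CP/r^2$. Frequencies are bounded, so Fatou's lemma removes the conditioning. This proves \eqref{eq:return}.

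Now restart at the first time in $(-2J,-J]$ at which $\nu_i\in\cR_r$, and apply Theorem~\ref{thm:walsh}(1) with $\beta=1$. Outside an event of probability at most $C/P+CP/r^2$, the rescaled process is asymptotically a Walsh process started at the vertex at a time in $[-2P,-P]$. At any later time, the shape of that process has law $\cI$ and is independent of its radius. The law of its radius at time zero converges in total variation to the exponential law as $P\to\infty$. Letting $r\to\infty$ and then $P\to\infty$ proves Theorem~\ref{thm:walsh}(3). Theorem~\ref{thm:birth}(1) is its marginal at time zero.
\end{proof}

\section{Geometry of the Incipient Attractor}\label{sec:geometry}

In this section $\mu=\mu_0$. Since $\cI$ does not depend on the initial measure, we may choose that measure freely.

\begin{proof}[Proof of Theorem~\ref{thm:critical}(2)]
By Proposition~\ref{prop:G}(i), $b_n\to0$ in probability. So almost every triple sampled from the limit shape is collinear, and the shape is carried by a line.

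Let $\rho$ be normalized length on a short smooth arc $s\mapsto x(s)$ of unit speed. Fix $s$ and take $v=x'(s)$. With a large constant $\mathfrak d_0$, define
\[
\mathfrak d_i=2\omega(f_i;v_{i-1},v_{i-1})\,\mathfrak d_{i-1}+8N_i^2e^{S_{i-1}},\qquad
Q_n=\sum_{i=1}^nN_i^2(\mathfrak d_{i-1}+e^{S_{i-1}}),
\]
and put $t=t(s)=1/(12Q_n)$. Consider any configuration with $x^0=x(s)$ in the subarc $|s'-s|\le t$. We claim that, for $i\le n$,
\[
A_i\le8tQ_i\le\log2,\qquad D_i\le4te^{S_i},\qquad \delta_i^u\le t\,\mathfrak d_i .
\]
This holds for $i=0$. If it holds before step $i$, the definition of $a_i$ gives the first bound. Then \eqref{eq:step} gives the second, and \eqref{eq:step} and \eqref{eq:angle} give the third. Thus $F_n$ multiplies \emph{all} distances in this subarc by $e^{S_n}$, up to a factor two.

Next we show that $Q_ne^{-\bS_n}$ is tight. The variables $d_i=(\mathfrak d_ie^{-\bS_i})^\alpha$ satisfy $d_i\le(2\omega)^\alpha d_{i-1}+CN_i^{2\alpha}e^{-\alpha W_{i-1}}$, and $W_i\le W_{i-1}+\log N_i$. By \eqref{eq:standing}, for large $C_0$ there is $\theta'<1$ with
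\[
\E[(C_0+W_i)d_i\mid\cF_{i-1}]\le\theta'(C_0+W_{i-1})d_{i-1}+Ce^{-\gamma W_{i-1}} .
\]
Lemma~\ref{lem:green} now gives $\sum_{i\le n}\E[(1+W_i)(d_i+e^{-\alpha W_i})]\le C\sqrt n$. As for the Az\'ema--Yor martingales \cite{AY}, write
\[
(1+\alpha W_n)e^{-\alpha\bS_n}=\alpha^2\int_0^\infty(L-S_n)\one_{\{n<\tau_L\}}e^{-\alpha L}\,dL .
\]
Optional stopping and Lemma~\ref{lem:green} give $\E[L-S_n;n<\tau_L\mid\cF_i]\le(L-S_i+C)\one_{\{i<\tau_L\}}$ for $i\le n$. Hence $\E[(1+W_n)e^{-\alpha\bS_n}\mid\cF_i]\le C(1+W_i)e^{-\alpha\bS_i}$, and
\[
\E\bigl[(1+W_n)(Q_ne^{-\bS_n})^\alpha\bigr]\le C\sum_{i=1}^n\E\bigl[(1+W_i)N_i^{2\alpha}(d_{i-1}+e^{-\alpha W_{i-1}})\bigr]\le C\sqrt n .
\]
Since $W_n/\sqrt n\tod\sigma_0|B_1|$, tightness follows, uniformly in $s$.

Put $R_n=R(\rho_n)$. By Proposition~\ref{prop:clouds}(iii), $R_nQ_ne^{-S_n}=R_ne^{W_n}\cdot Q_ne^{-\bS_n}$ is tight too. Let $E_n$ be the compact set of parameters $s$ at which it is at most $\Lambda$. The mean length of its complement is small for large $\Lambda$, uniformly in large $n$. For $s\in E_n$ and a ball $B$ of radius $hR_n$, the set of $s'$ with $|s'-s|<t(s)$ and $F_nx(s')\in B$ has length at most
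\[
ChR_ne^{-S_n}\le C\Lambda h\,t(s).
\]
Cover $E_n$ by finitely many of these intervals, with overlap at most two. Summing shows that the part of $\rho_n$ coming from $E_n$ gives mass at most $C\Lambda h$ to every ball of radius $hR_n$.

The shapes whose normalized representative dominates a measure of mass at least $1-\eta$ with this bound form a closed set. So, for each $\eta>0$, $\cI$-almost every shape has this property for some $\Lambda$. On a line, such a measure has a bounded density. The singular part of the shape therefore vanishes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:critical}(3)]
The shapes carried by a line form a closed set, and those with compact support are dense in it. Let $\varrho$ represent one of the latter. Take $0<\eta\le\frac1{10}$ and finitely many observables $\Phi_i$, scaled so that $\phi_i$ has supremum and Lipschitz constant (for the maximum norm) at most $\frac12$. It suffices to show that $\cI$ charges the closed set $\mathcal V=\{\max_i|\Phi_i-\Phi_i(\varrho)|\le2\eta\}$.

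Put $\eps=n^{-1/2}$ and start from $\mathrm{vol}$. By \eqref{eq:good} and \eqref{eq:donsker}, for a suitable $r$ the good levels reached by time $n/2$ have mean total length at least $c/\eps$. One time accounts for a length at most $r$. So the mean number of $i\le n/2$ with $\mathrm{vol}_i\in\cR_r$ is at least $c/(r\eps)$.

For large $w$, place a copy of $\varrho$ of diameter $e^{-w}$ on a smooth arc. Let $x^0$ be a point of its support and $v$ the unit tangent there. Almost every sample from the copy has $\ell_0>w-1$ and $\ell_0b_0<1$, because $\delta^u_0\le CD_0$. Hence the copy has a weak neighbourhood $\mathcal O$ in which every non-atomic $\rho$ has two properties: $|\Phi_i(\rho)-\Phi_i(\varrho)|\le\eta$ for all $i$, and all but a fraction $1/w$ of its samples satisfy these two inequalities.

Start from such a $\rho$. For $n/3\le n'\le n$, let $\cS=\{n'<\tau_{w/2},\ w/2-S_{n'}\ge1/\eps\}$. Lemmas~\ref{lem:killed} and~\ref{lem:freeze} give, for large $n$,
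\[
\Prob(\cS)\ge c\eps w,\qquad \E\Bigl[\int\min(1,A_{n'})\,d\rho^{\otimes k};\cS\Bigr]\le C\eps ,
\]
with constants independent of $w$. For large $w$, with probability at least $c\eps w/2$, the event $\cS$ occurs and the integral is at most $\eta$. Then $[\rho_{n'}]\in\mathcal V$. By \eqref{eq:step} and \eqref{eq:quantile}, also $R(\rho_i)\le Ce^{-w/2}$ for all $i\le n'$. So $\rho_i\notin\cR_r$ for these $i$, if $w$ is large in terms of $r$.

By (H5) and compactness, from each point of $\cR_r$ the set $\mathcal O$ is entered within $m_0$ steps with probability at least $p_0>0$, for some $m_0$. Consider the event that $\mathrm{vol}_i\in\cR_r$, that $\mathcal O$ is then entered within $m_0$ steps, and that the behaviour just described lasts until time $n$. The probabilities of these events, for $i\le n/2$, have a sum bounded below independently of $n$. At most $m_0+1$ of them occur together, since each forbids a later return to $\cR_r$. Hence $\liminf_n\Prob([\mathrm{vol}_n]\in\mathcal V)>0$, and $\cI(\mathcal V)>0$.
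\end{proof}

\section{A Compressible Kraichnan Flow}\label{sec:example}

Let $M=(\R/2\pi\mathbb Z)^2$, embedded as a flat torus in $\R^4$ and rescaled. Let $k$ run over $(1,0)$, $(0,1)$, $(1,1)$, $(1,-1)$, and put $\hat k=k/|k|$. For $\wp\in[\frac14,\frac34]$ consider
\[
\begin{aligned}
dx=\sum_k\frac1{|k|}\Bigl[&\sqrt\wp\;\hat k\,\bigl(\cos(k\cdot x)\,dB^{k,1}+\sin(k\cdot x)\,dB^{k,2}\bigr)\\
&+\sqrt{1-\wp}\;\hat k^\perp\bigl(\cos(k\cdot x)\,dB^{k,3}+\sin(k\cdot x)\,dB^{k,4}\bigr)\Bigr],
\end{aligned}
\]
with independent Brownian motions. The It\^o and Stratonovich forms agree. Let $\mu^\wp$ be the law of the time-one map.

\begin{proposition}
The family $(\mu^\wp)$ is weakly continuous and satisfies \textup{(H1)--(H5)}, with critical law $\mu^{1/2}$, $\lambda=\frac12-\wp$ and $\sigma_0=1$.
\end{proposition}

\begin{proof}
Continuity and (H1) are standard for smooth coefficients on a compact manifold \cite{Kunita}. A tangent vector solves
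\[
dv=\sum_k(\hat k\cdot v)\bigl(\sqrt\wp\,\hat k\,d\beta^k+\sqrt{1-\wp}\,\hat k^\perp d\tilde\beta^k\bigr),
\]
where the Brownian motions $\beta^k,\tilde\beta^k$ are independent of each other and of the base point. The base point is a nondegenerate Brownian motion. The four directions $\hat k$ are equally spaced. So the sums of $\cos^4$, $\cos^2\sin^2$ and $\cos^3\sin$ of their angles with $v$ equal $\frac32$, $\frac12$ and $0$. By It\^o's formula, $\arg v$ is a Brownian motion of variance $\frac32-\wp$, and $\log|v|$ is a Brownian motion of variance $\frac12+\wp$ with drift $\frac12-\wp$. The logarithm of the Jacobian has drift $-2\wp$, so the second exponent is $-\frac12-\wp$. This gives (H2) and (H3).

The covariance of the two-point motion at $(x,y)$ is nondegenerate if $\cos(k\cdot(x-y))\ne1$ for some $k$ and $\cos(k\cdot(x-y))\ne-1$ for some $k$. Both hold when $x\ne y$. So this motion is elliptic on the connected complement of the diagonal and has a positive continuous transition density there. This gives (H4).

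By the support theorem for flows \cite[Section~5.7]{Kunita}, the support of the law of $F_n$ contains all compositions of flows of the driving fields. Being closed, it contains those of their Lie brackets too. The identity
\[
[ae^{ik\cdot x},be^{il\cdot x}]=i\bigl((a\cdot l)b-(b\cdot k)a\bigr)e^{i(k+l)\cdot x}
\]
shows that the brackets span all trigonometric vector fields. So the support contains all compositions of flows of smooth vector fields. Most of the mass of a non-atomic measure lies in finitely many disjoint closed squares of small mass, and such a composition can move these squares into any prescribed small discs. This gives (H5).
\end{proof}

For this flow, as $\wp\uparrow\frac12$, we obtain $-(1-2\wp)\log R(\nu_0)\tod\mathcal E$. The magnified attractor converges in law to an absolutely continuous measure on a line, whose law has full support among such shapes.

\begin{thebibliography}{99}
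\bibitem{AC} R.~Atar and A.~Cohen, Serve the shortest queue and Walsh Brownian motion, \emph{Ann. Appl. Probab.} 29 (2019).
\bibitem{AY} J.~Az\'ema and M.~Yor, Une solution simple au probl\`eme de Skorokhod, \emph{S\'eminaire de Probabilit\'es XIII}, Springer, 1979.
\bibitem{BPY} M.~Barlow, J.~Pitman and M.~Yor, On Walsh's Brownian motions, \emph{S\'eminaire de Probabilit\'es XXIII}, Springer, 1989.
\bibitem{Bax91} P.~H.~Baxendale, Statistical equilibrium and two-point motion for a stochastic flow of diffeomorphisms, in \emph{Spatial Stochastic Processes}, Birkh\"auser, 1991.
\bibitem{Bax94} P.~H.~Baxendale, A stochastic Hopf bifurcation, \emph{Probab. Theory Related Fields} 99 (1994).
\bibitem{BS} P.~H.~Baxendale and D.~W.~Stroock, Large deviations and stochastic flows of diffeomorphisms, \emph{Probab. Theory Related Fields} 80 (1988).
\bibitem{BGH} J.~Bec, K.~Gaw\k{e}dzki and P.~Horvai, Intermittent distribution of tracers advected by a compressible random flow, arXiv:nlin/0310015.
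\bibitem{CLR} C.~Chalhoub, J.~S.~W.~Lamb and M.~Rasmussen, Critical exponents and near-critical limits for random matrix products, arXiv:2611.34333.
\bibitem{CGS} M.~Cranston, B.~Gess and M.~Scheutzow, Weak synchronization for isotropic flows, \emph{Discrete Contin. Dyn. Syst. Ser. B} 21 (2016).
\bibitem{DKK} D.~Dolgopyat, V.~Kaloshin and L.~Koralov, Sample path properties of the stochastic flows, \emph{Ann. Probab.} 32 (2004).
\bibitem{GTO} C.~Gonz\'alez-Tokman and R.~Oldfield, The transition between synchronization and chaos for random Blaschke products, arXiv:2607.15488.
\bibitem{GHL} V.~P.~H.~Goverse, A.~J.~Homburg and J.~S.~W.~Lamb, Intermittent two-point dynamics at the transition to chaos for random circle endomorphisms, arXiv:2503.08244.
\bibitem{GPW} A.~Greven, P.~Pfaffelhuber and A.~Winter, Convergence in distribution of random metric measure spaces, \emph{Probab. Theory Related Fields} 145 (2009).
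\bibitem{Kesten} H.~Kesten, The incipient infinite cluster in two-dimensional percolation, \emph{Probab. Theory Related Fields} 73 (1986).
\bibitem{Kunita} H.~Kunita, \emph{Stochastic Flows and Stochastic Differential Equations}, Cambridge University Press, 1990.
\bibitem{LY} F.~Ledrappier and L.-S.~Young, Entropy formula for random transformations, \emph{Probab. Theory Related Fields} 80 (1988).
\bibitem{LeJan} Y.~Le Jan, \'Equilibre statistique pour les produits de diff\'eomorphismes al\'eatoires ind\'ependants, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 23 (1987).
\bibitem{LePage} \'E.~Le Page, Th\'eor\`emes limites pour les produits de matrices al\'eatoires, in \emph{Probability Measures on Groups}, Springer, 1982.
\bibitem{Nummelin} E.~Nummelin, A splitting technique for Harris recurrent Markov chains, \emph{Z. Wahrsch. Verw. Gebiete} 43 (1978).
\bibitem{PP} I.~Pavlyukevich and A.~Pilipenko, Walsh's Brownian motion and Donsker scaling limits of perturbed random walks, arXiv:2310.10809.
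\bibitem{Schoenberg} I.~J.~Schoenberg, Metric spaces and positive definite functions, \emph{Trans. Amer. Math. Soc.} 44 (1938).
\bibitem{Walsh} J.~B.~Walsh, A diffusion with a discontinuous local time, \emph{Ast\'erisque} 52--53 (1978).
\bibitem{YOC} L.~Yu, E.~Ott and Q.~Chen, Transition to chaos for random dynamical systems, \emph{Phys. Rev. Lett.} 65 (1990), 2935.
\end{thebibliography}

\end{document}
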